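\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\newcommand{\qed}{\unskip\nobreak\hfill\mbox{ $\Box$}\par\medskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pair}[2]{\left\langle #1,#2\right\rangle}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}

\begin{document}

\title{Irrationality of $p$-adic Hurwitz zeta values:\\ higher weights and general denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Beukers proved that the $p$-adic Hurwitz zeta values of weights $2$ and $3$ at $a/F$ are
irrational when the $p$-part of $F$ is somewhat larger than $\sqrt F$, and for all
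powers $F>2$ of $p$. We extend the second statement to weights $4$ and $5$, for every prime
$p$. In the first statement we replace $\sqrt F$ by $\exp((\log F)^{2/3+\epsilon})$ for large $F$,
in every weight, and we obtain linear independence over number fields of bounded degree.
One consequence is the linear independence of $1,\zeta_3(2),\zeta_3(4)$ over $\Q$.
\end{abstract}

\section{Introduction}
Few values of Kubota--Leopoldt $L$-functions at integers $k\ge2$ are known to be
irrational. The first ones were found by Calegari \cite{Cal05}. Beukers \cite{Beu08} then showed that they
belong to an infinite family of irrational values of the $p$-adic Hurwitz zeta function.
To describe this family, let $B_j$ be the Bernoulli numbers and put
$$Z_k(t)=\frac1{k-1}\sum_{j\ge0}\binom{1-k}{j}B_j\,t^{1-k-j},\qquad
W_k(t)=2^{1-k}Z_k(t/2)-Z_k(t).$$
These are the asymptotic expansions of $\sum_{n\ge0}(t+n)^{-k}$ and $\sum_{n\ge0}(-1)^n(t+n)^{-k}$.
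Throughout the paper $x=a/F$ is a fraction in lowest terms with $p^r\|F$, $r\ge1$, and
$Z_k(x),W_k(x)$ denote the sums of the series in $\Q_p$. Up to a normalising factor, given in the
Appendix, $Z_k(x)$ is the $p$-adic Hurwitz zeta value of weight $k$.

The series $\Theta,R,T$ of \cite{Beu08} are $-2W_2,-Z_2,2Z_3$. The main theorems of that paper
(7.2, 9.2 and 11.2) say that their values at $x$ are irrational if
\begin{equation}\label{old}
\log F+\sum_{q|F}\frac{\log q}{q-1}+c<2r\log p+2\frac{\log p}{p-1},
\end{equation}
where $q$ runs over primes and $c=1,2,3/2$ respectively. Beukers deduces that $Z_2(x)$ and $Z_3(x)$ are
irrational for every $F=p^r>2$. There are two limitations. The weight is at most $3$, and
(\ref{old}) forces $p^r>\sqrt F$.

Higher weights have since been reached for large primes, and for a few individual numbers.
Bel \cite{Bel19} proved that $Z_4(1/p)$ is irrational for $p\ge19$.
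Kawashima and Po\"els \cite{KP25}, improving on \cite{Bel10}, gave a criterion for the
linear independence of $1,Z_2(x),\ldots,Z_k(x)$. It requires $p^r>F^{1-1/k}$. In \cite{KP26} they
show that $1,Z_3(1/p),Z_5(1/p)$ are independent for $p\ge89$, that $Z_7(1/p)$ can be added for
$p\ge7\cdot10^5$, and that $1,W_2(2/p),W_4(2/p)$ are independent for $p\ge431$.
The irrationality of $\zeta_2(5)$ is due to Calegari, Dimitrov and Tang \cite{CDT25}, with a second
proof in \cite{LSZ25}. That of $\zeta_2(7)$ and $\zeta_3(5)$ is due to Kilani, see \cite{Kil26} and the
introduction of \cite{Lai26}.

We improve on both limitations. Our main results are Theorems \ref{mainI} and \ref{mainII}.
The first concerns arbitrary denominators. For given $k$ and $\epsilon>0$ it shows that
$$1,\ Z_2(x),\ldots,Z_k(x),\ W_2(x),\ldots,W_k(x)$$
are linearly independent, even over number fields of bounded degree, as soon as $F$ is large and
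$$r\log p\ge(\log F)^{2/3+\epsilon}.$$
In particular the exponent $1/2$ in Beukers' theorems can be replaced by any positive number.

The second is an explicit criterion for $F=p^r$. For \emph{every} prime power $F>2$ it implies that
$Z_4(x)$, $Z_5(x)$ and $W_3(x)$ are irrational and that $1,W_2(x),W_4(x)$ are linearly independent over $\Q$.
It gives the independence of $1,Z_3(x),Z_5(x)$ for $F>3$, and of $1,Z_3(x),Z_5(x),Z_7(x)$ for $F\ge37$.
Consequences for $L$-values are listed in Corollary \ref{Lvalues}.

One expects $Z_k(x)$ to be irrational for all $k\ge2$ and all $F>2$ divisible by $p$. We do not prove this. Our theorems leave
open the case where $k$ is large compared with $\log F$, and the case where $p^r$ is very small compared with $F$.

In Sections \ref{padeI} and \ref{appI} we approximate many powers of one series simultaneously, using Siegel's lemma.
This device comes from the theory of $G$-functions, see Bombieri \cite{Bom81}.
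In Sections \ref{padeII} and \ref{appII} we use Hankel determinants. Here we follow the method of Fauzan's
proof of $\zeta(5)\notin\Q$ \cite{Fau26}, which has a forerunner in \cite{Zud17} and was applied $p$-adically by Kilani.
The grouping of poles into residue classes and the use of orthogonal polynomials can be found in Lai's paper \cite{Lai26}.
The symmetry $t\mapsto1-t$ was exploited in \cite{KP26}.
Both of our proofs work with the single series given by a hypothetical linear relation, at many translates of $x$.
Both obtain non-vanishing from the zero estimate of Section \ref{diff}.

\section{Arithmetic considerations}
The letter $\ell$ always denotes a prime and $v_\ell$ is the $\ell$-adic valuation. We write
$d_n={\rm lcm}(1,\ldots,n)$ and $z_+=\max(z,0)$. We use the prime number theorem, also for arithmetic
progressions. In particular $\log d_n\sim n$ and
\begin{equation}\label{mertens}
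\sum_{\ell\le A}\frac{\log\ell}{\ell-1}=\log A-\gamma+o(1),
\end{equation}
where $\gamma$ is Euler's constant.

Let $\cB$ be the linear form on polynomials in $u$ with $\cB(u^j)=B_j$, where $B_1=-1/2$.
It has the classical properties
\begin{equation}\label{bern1}
\cB\binom uj=\frac{(-1)^j}{j+1},\quad \cB(\psi(u+1)-\psi(u))=\psi'(0),\quad \cB(\psi(-1-u))=\cB(\psi(u)),
\end{equation}
\begin{equation}\label{bern2}
\cB(\psi(u))=\frac1\ell\sum_{c=0}^{\ell-1}\cB(\psi(c+\ell u)).
\end{equation}
By the von Staudt--Clausen theorem $v_\ell(B_j)\ge-1$, and $v_\ell(B_j)\ge0$ unless $j$ is a
positive multiple of $\ell-1$.

We call $\phi\in\Q[t]$ \emph{integer-valued at $\ell$} if $\phi(\Z_\ell)\subset\Z_\ell$, and
\emph{integer-valued} if this holds for all $\ell$.

\begin{lemma}\label{divided}
Let $\phi$ be integer-valued at $\ell$, of degree $<n$, and let $c\in\Q\cap\Z_\ell$. Then
$d_n(\phi(t)-\phi(c))/(t-c)$ is integer-valued at $\ell$, and $d_n\cB(\phi(u))\in\Z_\ell$.
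\end{lemma}

{\bf Proof}. The polynomial $\phi$ is a $\Z_\ell$-combination of the $\binom{t-c}{j}$ with $j<n$, and
$\binom{t-c}{j}/(t-c)=\frac1j\binom{t-c-1}{j-1}$ for $j\ge1$. For the second claim take $c=0$ and use (\ref{bern1}).
\qed

\begin{lemma}\label{denom}
Let $0<x<1$. If $\phi$ is integer-valued of degree $\le n$, then $F^{2n}\phi(x)\in\Z$. The numbers
$1/(x+j)$, $0\le j<n$, have a common denominator which is at most $d_{n+1}F^{2n}$.
\end{lemma}

{\bf Proof}. If $\ell\nmid F$ then $\phi(x)\in\Z_\ell$. If $\ell|F$ we use $n!\,\phi\in\Z[t]$ and $v_\ell(n!)\le n$.
Now take $\phi=\binom{t+n-1}{n}$, so that $0<\phi(x)<1$. By Lemma \ref{divided} each $d_{n+1}\phi(t)/(t+j)$ is
integer-valued. Hence the integer $d_{n+1}F^{2n}\phi(x)$ is a common denominator.
\qed

\begin{lemma}\label{minors}
Let $H=\sum_sH_s$ be a sum of square matrices over $\Q$. Suppose that all minors of $H_s$ have $\ell$-adic valuation
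at least $-e_s$, where $e_s\ge0$. Then $v_\ell(\det H)\ge-\sum_se_s$.
\end{lemma}

{\bf Proof}. By multilinearity and Laplace expansion, $\det H$ is a signed sum of products
containing one, possibly empty, minor of each $H_s$.
\qed

\section{Some identities}
We work with formal Laurent series in $1/t$. For $i\ge2$ and $h=1,2$ put
$$U_{i,h}(t)=\cB\big((t+hu)^{1-i}\big)=\sum_{j\ge0}(-h)^j\binom{j+i-2}{i-2}B_j\,t^{1-i-j}.$$
Then $(i-1)Z_i=U_{i,1}$ and $(i-1)W_i=U_{i,2}-U_{i,1}$.

\begin{proposition}\label{functional}
We have
\begin{enumerate}
\item $Z_i(t)-Z_i(t+1)=t^{-i}$ and $Z_i(1-t)=(-1)^{i-1}Z_i(t)$,
\item $2^iW_i(t)=Z_i(t/2)-Z_i((t+1)/2)$,
\item $W_i(t)+W_i(t+1)=t^{-i}$ and $W_i(1-t)=(-1)^iW_i(t)$.
\end{enumerate}
\end{proposition}

{\bf Proof}. Part 1 is (\ref{bern1}), applied coefficientwise. Formula (\ref{bern2}) with $\ell=2$ gives
$2^iZ_i(t)=Z_i(t/2)+Z_i((t+1)/2)$, whence part 2. Part 3 follows from parts 1 and 2.
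\qed

All these series have $p$-adically bounded coefficients, so the identities remain true at $t=x$. In particular, a
shift of $x$ by an integer does not affect any of our theorems. We assume from now on that $0<x<1$.

Let $\pair g\phi$ denote the coefficient of $1/t$ in the product $g\phi$. For a polynomial $\phi$ we have
\begin{equation}\label{pairing}
\pair{U_{i,h}}{\phi}=\frac{\cB\big(\phi^{(i-2)}(-hu)\big)}{(i-2)!}
=\frac{1}{2\pi\ii\,h\,(i-2)!}\int_{{\rm Re}\,t=1/2}\phi^{(i-2)}(t)\frac{\pi^2\,dt}{\sin^2(\pi t/h)}.
\end{equation}
The second equality is the classical formula
$B_j=\frac\pi2\int_\R(-\frac12+\ii\tau)^j\cosh^{-2}(\pi\tau)\,d\tau$, followed by a shift of the contour if $h=2$.

\begin{lemma}\label{products}
Let $g$ be a product of $b\ge1$ series $U_{i,h}$ with $i\le k$. Let $\phi$ be integer-valued at $\ell$, of
degree $<n$. Then
$$v_\ell(\pair g\phi)\ge-kb\,v_\ell(d_n)\quad\mbox{and}\quad
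v_\ell(\pair g\phi)\ge-2\left\lfloor\frac{n-1}{\ell-1}\right\rfloor.$$
\end{lemma}

{\bf Proof}. We obtain $\pair g\phi$ by applying $\cB$, in each variable, to the polynomial
$$\Phi(u_1,\ldots,u_b)=\Big\langle\prod_{s=1}^b(t+h_su_s)^{1-i_s},\phi\Big\rangle,$$
which has degree $<n$. We have $\pair{1/(t-c)}\phi=\phi(c)$, and
$$\pair{\frac{g_1}{t-c}}{\phi}=\pair{g_1}{\frac{\phi(t)-\phi(c)}{t-c}}\qquad\mbox{if }g_1=O(1/t).$$
So Lemma \ref{divided} shows that $d_n^{(k-1)b}\Phi$ maps $\Z^b$ into $\Z_\ell$. Each of the $b$ applications of $\cB$
costs one more factor $d_n$. This proves the first bound.

The coefficient of $t^{-s-1}$ in $g$ is an integer combination of products $B_{j_1}\cdots B_{j_b}$ with
$j_1+\cdots+j_b\le s$. Its valuation is therefore at least $-\lfloor s/(\ell-1)\rfloor$. Since
$(n-1)!\,\phi\in\Z_\ell[t]$, the second bound follows.
\qed

\section{Difference equations}\label{diff}
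Let $K\subset\C_p$ be a number field and let
$$f=\sum_{i=2}^k(c_iZ_i+c_i'W_i),\qquad c_i,c_i'\in K\mbox{ not all zero}.$$
By Proposition \ref{functional},
\begin{equation}\label{step2}
f(t)-f(t+2)=\varrho(t):=\sum_{i=2}^k\left(\frac{c_i+c_i'}{t^i}+\frac{c_i-c_i'}{(t+1)^i}\right).
\end{equation}
The function $\varrho$ is not of the form $g(t+2)-g(t)$ with $g\in K(t)$. Indeed, such a difference cannot have exactly one
pole in a coset of $2\Z$. The following statement takes the place of Shidlovskii's lemma.

\begin{proposition}\label{zero}
Let $S$ be a finite set of rational numbers $\alpha$ with $|\alpha|_p>1$ which is a union of at most four
arithmetic progressions of difference $2$. Let $P\in K[t,y]$ be non-zero, with $\deg_tP\le n$ and $\deg_yP\le m$.
Suppose that $P(t,f(t))=O(t^{-N})$ and that $P(\alpha,f(\alpha))=0$ for all $\alpha\in S$. Then
$$N+|S|\le mn+c(k,m),\qquad c(k,m)=2km^2(m+1)+4m.$$
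\end{proposition}

{\bf Proof}. Let $\sigma$ be the automorphism $t\mapsto t+2$, $y\mapsto y-\varrho(t)$ of $K(t)[y]$, and let
$\mu=\deg_yP$. We claim that $P,\sigma P,\ldots,\sigma^\mu P$ are linearly independent over $K(t)$.
Otherwise they span a $\sigma$-stable space $V$ of dimension at most $\mu$. If
$Q=y^e+g(t)y^{e-1}+\cdots$ lies in $V$ and $e\ge1$, then so does
$$\sigma Q-Q=\big(g(t+2)-g(t)-e\varrho(t)\big)y^{e-1}+\cdots,$$
which has degree exactly $e-1$. Hence $V$ has elements of all degrees $\mu,\ldots,1,0$, a contradiction.

So the determinant $E(t)$ whose $j$-th row consists of the coefficients of $\sigma^jP$, $0\le j\le\mu$, is not zero.
Its entries are $O(t^n)$ and their denominators divide $q(t)=\prod_{0\le j<2m}(t+j)^{km}$. By (\ref{step2}),
$$(\sigma^jP)(t,f(t))=P(t+2j,f(t+2j))=O(t^{-N}).$$
A column operation replaces the column of constant terms by these series. Thus $E=O(t^{\mu n-N})$, and
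$q^{m+1}E$ is a non-zero polynomial of degree at most $mn-N+2km^2(m+1)$.

If $\alpha,\alpha+2,\ldots,\alpha+2\mu$ all lie in $S$, then the matrix at $t=\alpha$ annihilates the vector
$(1,f(\alpha),\ldots,f(\alpha)^\mu)$, so $E(\alpha)=0$. There are at least $|S|-4m$ such $\alpha$.
\qed

\section{Pad\'e approximations I}\label{padeI}
Let $f$ be as in Section \ref{diff} and let $\cO$ be the ring of integers of $K$. After scaling, $f$ is an
$\cO$-combination of the $U_{i,h}$. Fix an integer $m\ge2$. For a large integer $J$ put
$$n=kmJ,\qquad M=mn,\qquad N=M-J.$$
In this section and the next, $X\ll Y$ means that $X\le CY$ with an \emph{absolute} constant $C$, for all
$J$ beyond a bound which may depend on $K,f,m,p,x$.

\begin{proposition}\label{auxiliary}
There is a non-zero $P=\sum_{b=0}^mP_b(t)y^b$ with the following properties.
\begin{enumerate}
\item Each $P_b$ is an $\cO$-combination of the $\binom ti$, $0\le i<n$.
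\item $P(t,f(t))=O(t^{-N})$.
\item Under every embedding of $K$ in $\C$ we have $\log|P_b(z)|\ll km^2M\log(km)$ for $0\le z\le n$.
\end{enumerate}
\end{proposition}

{\bf Proof}. Put $P_b=\sum_{i<n}p_{ib}\binom ti$ for $1\le b\le m$. We impose on the $M$ unknowns $p_{ib}$ the $N$ equations
\begin{equation}\label{system}
\sum_{i,b}p_{ib}\pair{f^b}{\binom ti\binom tj}=0,\qquad0\le j<N.
\end{equation}
They say that $\sum_{b\ge1}P_bf^b$ is a polynomial up to $O(t^{-N-1})$.

We apply the first bound of Lemma \ref{products} for $\ell\le J$ and the second for $\ell>J$. This gives a positive integer $Q$
such that $Q\pair{f^b}\phi\in\cO$ for $1\le b\le m$ and all integer-valued $\phi$ of degree $<2M$, with
$$\log Q\le km\sum_{\ell\le J}\log(2M)+4M\sum_{J<\ell\le2M}\frac{\log\ell}{\ell-1}\ll M\log(km).$$

Fix a complex embedding. As $2^j|B_j|\le4\,j!$, the coefficient of $t^{-s-1}$ in $f^b$ has absolute value at most
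$C_1(s+1)^ms!$, with $C_1=C_1(f,m)$. For $\phi=\sum\phi_st^s$ put $\|\phi\|_1=\sum|\phi_s|s!$.
Expanding $(1-1/3)^{-u}$ shows that $\binom{u+i-1}i\le3^i(3/2)^u$ for $u\ge0$. Hence
$$\left\|\binom ti\binom tj\right\|_1\le\int_0^\infty\binom{u+i-1}i\binom{u+j-1}je^{-u}du\le6\cdot3^{i+j}.$$
After multiplication by $Q$, the coefficients of (\ref{system}) therefore lie in $\cO$ and have all conjugates bounded by some
$H$ with $\log H\ll M\log(km)$. Siegel's lemma \cite[Ch.~I, \S2]{Lan66} gives a non-zero solution in $\cO$ whose
conjugates are at most $C_K(C_KMH)^{N/(M-N)}$. Since $N/(M-N)\le km^2$, part 3 holds for $b\ge1$.

Let $-P_0$ be the polynomial part of $\sum_{b\ge1}P_bf^b$, so that part 2 holds. Explicitly,
$$P_0(z)=-\sum_{b\ge1}\pair{f^b}{\frac{P_b(t)-P_b(z)}{t-z}}.$$
By Lemma \ref{divided}, $d_nQP_0$ maps $\Z$ into $\cO$, so it is an $\cO$-combination of binomials.
For $z\ge0$ the inequality $z^j\le j!\,e^z$ gives $\|(\phi(t)-\phi(z))/(t-z)\|_1\le e^z\|\phi\|_1$.
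So part 3 holds for $P_0$ too. Finally we multiply all $P_b$ by $d_nQ$.
\qed

\section{Application I}\label{appI}

\begin{proposition}\label{estimatesI}
Suppose that $f(x)\in K$. Let $P$ be as in Proposition \ref{auxiliary}, let $\alpha=x+2j$ with $0\le j<2J$,
and put $V=P(\alpha,f(\alpha))$. Then $V\in K$ and
\begin{enumerate}
\item $\log|V|\ll km^2M\log(km)$ under every complex embedding,
\item $V$ has a denominator whose logarithm is $\ll n\log F$,
\item $|V|_p\le p^m2^np^{-rN}$.
\end{enumerate}
\end{proposition}

{\bf Proof}. By (\ref{step2}) we have $f(\alpha)=f(x)-\sum_{i<j}\varrho(x+2i)\in K$. The conjugates of this number are bounded
independently of $j$, and $\alpha<4J\le n$. This gives part 1.

By Lemma \ref{denom}, $F^{2n}P_b(\alpha)\in\cO$, and $f(\alpha)$ has a denominator at most
$C_2(d_{4J+1}F^{8J})^k$, with $C_2$ independent of $J$. Part 2 follows because $kmJ=n$.

The coefficients of the series $P(t,f(t))$ have $p$-adic absolute value at most $p^m|n!|_p^{-1}\le p^m2^n$.
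The series is $O(t^{-N})$ and $|\alpha|_p=p^r$, which gives part 3.
\qed

\begin{theorem}\label{mainI}
There is an effectively computable absolute constant $C$ with the following property.
Let $k\ge2$, let $x=a/F$ be in lowest terms with $p^r\|F$, $r\ge1$, and let $K\subset\C_p$ be a number field. Put
$\kappa=[K:\Q]\log F/(r\log p)$ and suppose that
$$\log F\ge C\,k\,\kappa^3\log(k\kappa).\eqno{\rm(I)}$$
Then the $2k-1$ numbers $1,Z_2(x),\ldots,Z_k(x),W_2(x),\ldots,W_k(x)$ are linearly independent over $K$.
\end{theorem}

{\bf Proof}. A linear relation provides a series $f$ as in Section \ref{padeI} with $f(x)\in K$. Fix $m\ge2$ and let $J$ be large.
Then $N+2J=mn+J>mn+c(k,m)$. By Proposition \ref{zero}, one of the $2J$ numbers $V$ of Proposition \ref{estimatesI}
is not zero. Let $Q'$ be its denominator. The norm of $Q'V$ is a non-zero integer of $p$-adic absolute value at most
$|V|_p$. Its ordinary absolute value is thus at least $|V|_p^{-1}$. By Proposition \ref{estimatesI},
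$$rN\log p\ll[K:\Q]\big(km^2M\log(km)+n\log F\big).$$
We divide by $[K:\Q]M$ and use $N\ge M/2$. With an absolute constant $C_3\ge1$ we get
$$\frac{\log F}\kappa\le C_3\left(km^2\log(km)+\frac{\log F}m\right).$$
Choose $m=\lceil2C_3\kappa\rceil$. Then $\log F\le2C_3\kappa km^2\log(km)$. Since $\kappa\ge1$, this
contradicts (I) if $C$ is large enough.
\qed

\begin{corollary}
Let $k\ge2$, $\delta\ge1$ and $\epsilon>0$. There is an $F_0=F_0(k,\delta,\epsilon)$ such that the conclusion of Theorem
\ref{mainI} holds whenever $F\ge F_0$, $[K:\Q]\le\delta$ and $r\log p\ge(\log F)^{2/3+\epsilon}$.
In that range neither $Z_k(x)$ nor $W_k(x)$ is algebraic of degree $\le\delta$.
\end{corollary}

{\bf Proof}. We have $\kappa\le\delta(\log F)^{1/3-\epsilon}$, so (I) holds for large $F$.
\qed

For example, let $F=30^s$ with $s$ large. Then $Z_k(a/F)$ is irrational in each of $\Q_2$, $\Q_3$ and $\Q_5$.
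Condition (\ref{old}) fails at all three primes, whatever $s$ is.

\section{Pad\'e approximations II}\label{padeII}
From now on $F=p^r>2$. Let $2\le k_0\le k$ with $k_0\equiv k \pmod 2$, and let $I=\{k_0,k_0+2,\ldots,k\}$.
We treat two cases together, distinguished by $h$:
$$f=\sum_{i\in I}c_iZ_i\quad(h=1),\qquad\qquad f=\sum_{i\in I}c_iW_i\quad(h=2).$$
Here $c_i\in(i-1)\Z$ are not all zero. With $\varepsilon=(-1)^{h-1}$ and $\rho(t)=\sum c_it^{-i}$ we have
\begin{equation}\label{step1}
f(t)-\varepsilon f(t+1)=\rho(t),\qquad f(1-t)=(-1)^{k+h}f(t).
\end{equation}
Assume that $f(x)\in\Q$. For a large integer $A$ put
$$S_1=\{x+j:-A\le j<A\},\qquad S_2=\{1-x+j:-A\le j<A\}.$$
These sets are disjoint because $2x\notin\Z$. Let $S=S_1\cup S_2$ and $D(t)=\prod_{\alpha\in S}(t-\alpha)$.
By (\ref{step1}) the numbers $f(\alpha)$, $\alpha\in S$, are rational, and their ordinary absolute values are bounded independently of $A$.
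For polynomials $\phi$ define
$$\cL(\phi)=\pair f{\frac\phi D}-\sum_{\alpha\in S}f(\alpha)\frac{\phi(\alpha)}{D'(\alpha)},\qquad
\Delta_n=\det\big(\cL(t^{i+j})\big)_{0\le i,j<n}\in\Q.$$
The first term of $\cL(\phi)$ depends only on the polynomial part of $\phi/D$. The polynomials orthogonal with respect to $\cL$ are
denominators of rational functions which approximate $f$ at infinity and interpolate it on $S$. This is what the next proof uses.

\begin{proposition}\label{nonvanishing}
Let $c=c(k,1)$ and $n_0\ge4A$. Then at least one of $\Delta_{n_0},\ldots,\Delta_{n_0+c}$ is not zero.
\end{proposition}

{\bf Proof}. Suppose that all of them vanish. Let $n_1<n_0$ be maximal with $\Delta_{n_1}\ne0$, where $\Delta_0=1$.
There is a monic polynomial $e$ of degree $n_1$ with $\cL(et^j)=0$ for $j<n_1$. Suppose $j$ is the first index with $\cL(et^j)\ne0$.
On the basis $1,t,\ldots,t^{n_1-1},e,te,\ldots,t^{j-n_1}e$ the bilinear form $\cL(\phi\psi)$ is block diagonal.
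The first block has determinant $\Delta_{n_1}$, and the second is anti-triangular with non-zero anti-diagonal. So $\Delta_{j+1}\ne0$.
It follows that $\cL(et^j)=0$ for all $j<n_0+c$.

Now $\cL(et^j)$ is the coefficient of $t^{-j-1}$ in
$$\frac{e(t)f(t)}{D(t)}-\sum_{\alpha\in S}\frac{e(\alpha)f(\alpha)}{D'(\alpha)(t-\alpha)}.$$
Multiplying by $D$, we find a polynomial $g$ with $ef-g=O(t^{4A-n_0-c-1})$ and $g(\alpha)=e(\alpha)f(\alpha)$ on $S$.
In particular $\deg g\le n_1$. Proposition \ref{zero}, applied to $P=ey-g$, gives $n_0+c+1\le n_1+c$. This is false.
\qed

We need a $p$-adic and a complex expression for $\cL$.

\begin{proposition}\label{expressions}
Let $\phi\in\Q[t]$.
\begin{enumerate}
\item If $1/D=\sum_{s\ge0}a_st^s$, then $\cL(\phi)=\sum_{s\ge0}a_s\pair f{t^s\phi}$ in $\Q_p$.
\item We have
$$\cL(\phi)=\int_\R\frac{\phi(\frac12+\ii\tau)}{D(\frac12+\ii\tau)}w(\tau)\,d\tau
+\sum_{\alpha\in S}\xi_\alpha\frac{\phi(\alpha)}{D'(\alpha)},$$
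where $w$ and $\xi_\alpha$ do not depend on $\phi$, $|w(\tau)|\le C_4e^{-2\pi|\tau|/h}$ and $|\xi_\alpha|\le C_4$, with $C_4=C_4(f,x)$.
\end{enumerate}
\end{proposition}

{\bf Proof}. The form $\pair f\cdot$ extends continuously from polynomials to power series in $t$ whose coefficients tend to $0$
in $\Q_p$. The extension maps $1/(t-\alpha)=-\sum_s\alpha^{-s-1}t^s$ to $-f(\alpha)$. By partial fractions it maps
$\phi/D$ to $\cL(\phi)$. This is part 1.

Integration by parts in (\ref{pairing}) gives $\pair fq=\int_\R q(\frac12+\ii\tau)w(\tau)d\tau$ for polynomials $q$, with $w$ as stated.
Part 2 follows by partial fractions, with
$\xi_\alpha=-f(\alpha)-\int_\R(\frac12+\ii\tau-\alpha)^{-1}w(\tau)d\tau$. These numbers are bounded since $|\alpha-\frac12|\ge1/(2F)$.
\qed

\section{Application II}\label{appII}
Fix a real number $\nu\ge4$. By Proposition \ref{nonvanishing} we can choose, for each large $A$, an integer $n=\nu A+O(1)$ with $n\ge4A$
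and $\Delta:=\Delta_n\ne0$. We estimate $\Delta$ at every place. Implied constants now depend on $f,x,\nu$, but not on $A$ or $\ell$.

Put $G(z)=\frac12z^2\log z-\frac34z^2$, with $G(0)=0$, and
\begin{eqnarray*}
G_1(\nu)&=&G(\nu)+G(\nu-4)-4G(2)-(\nu-2)^2\log4,\\
G_2(\nu)&=&2G(\tfrac\nu2)+4G(\tfrac\nu2-1)+2G(\tfrac\nu2-2)-2G(2)-4G(1)+\tfrac{16}3(\log2)^{3/2}.
\end{eqnarray*}

\begin{proposition}\label{arch}
We have $\log|\Delta|\le n(n-4A)\log A+G_h(\nu)A^2+o(A^2)$.
\end{proposition}

{\bf Proof}. For $e\in\C[t]$ put
$$\|e\|^2=\int_\R\frac{|e(\frac12+\ii\tau)|^2}{|D(\frac12+\ii\tau)|}\exp(-2\pi|\tau|/h)\,d\tau+\sum_{\alpha\in S}\frac{|e(\alpha)|^2}{|D'(\alpha)|}.$$
Proposition \ref{expressions} and the Cauchy--Schwarz inequality give $|\cL(e_1e_2)|\le C_4\|e_1\|\,\|e_2\|$.
We compute $\Delta$ on the basis formed by the $D/(t-\alpha)$, $\alpha\in S$, and the $Dq_j$, $0\le j<n-4A$. Here
$q_j$ is the monic polynomial of degree $j$ which minimises $N_j=\|Dq_j\|^2$.
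The determinant of this basis with respect to the monomials has square $\pm\prod_\alpha D'(\alpha)$. Moreover
$\|D/(t-\alpha)\|^2\le|D'(\alpha)|+4F^2N_0$. Expanding the determinant into its $n!$ terms we find
\begin{equation}\label{hadamard}
\log|\Delta|\le\sum_{j<n-4A}\log N_j+\sum_{\alpha\in S}\left(\log\frac{N_0}{|D'(\alpha)|}\right)_++O(A\log A).
\end{equation}

If $\alpha$ is $x+j$ or $1-x+j$, then $|\frac12+\ii\tau-\alpha|\le|j+\frac12+\ii\tau|\,(1+|j+\frac12|^{-1})$. Hence
$$|D(\tfrac12+\ii\tau)|\exp(-2\pi|\tau|/h)\le A^{O(1)}\,|\Gamma(A+\tfrac12+\ii\tau)|^4\cosh^{h-1}(\pi\tau).$$
The orthogonal polynomials for the weight $|\Gamma(A+\frac12+\ii\tau)|^4\cosh^{h-1}(\pi\tau)$ on $\R$ are known \cite[\S\S9.3, 9.4]{KLS10}.
For $h=1$ they are the continuous Hahn polynomials with all four parameters equal to $A+\frac12$. For $h=2$ and degree
$j=2i+c$, $c\in\{0,1\}$, they are $\tau^c$ times the continuous dual Hahn polynomials in $\tau^2$ with parameters $A+\frac12,A+\frac12,c$
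(the value $c=0$ is reached by continuity). The squared norms of the monic polynomials are, respectively,
$$2\pi\,\frac{j!\,(j+2A)!^4\,(j+4A)!}{(2j+4A)!\,(2j+4A+1)!}\qquad\mbox{and}\qquad
\pi\,i!\,(i+2A)!\,\Gamma(i+A+c+\tfrac12)^2.$$
These bound $N_j$ up to a factor $A^{O(1)}$. By Stirling's formula,
$$\sum_{j<zA}\log j!=\tfrac12z^2A^2\log A+G(z)A^2+O(A\log A).$$
So the first sum in (\ref{hadamard}) is at most $n(n-4A)\log A+G_h(\nu)A^2+o(A^2)$, where for $h=2$ the last term of $G_2$ is omitted.

For $\alpha=x+j$ or $1-x+j$ we have
$$|D'(\alpha)|\ge A^{-O(1)}(A+j)!^2(A-j)!^2\ge A^{-O(1)}A!^4\exp(2j^2/A),$$
because $(1+s)\log(1+s)+(1-s)\log(1-s)\ge s^2$. Also $N_0\le A^{O(1)}4^{(h-1)A}A!^4$.
If $h=1$, the second sum in (\ref{hadamard}) is therefore $O(A\log A)$. If $h=2$, it is at most
$$4A^2\int_\R(\log2-s^2)_+\,ds+O(A\log A)=\tfrac{16}3(\log2)^{3/2}A^2+O(A\log A).$$
\qed

\begin{proposition}\label{small}
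For large $A$ we have
\begin{enumerate}
\item $\log|\Delta|_p\le-4An\log F-n^2\frac{\log p}{p-1}+O(A\log A)$,
\item $\log|\Delta|_\ell\le-n(n-4A)\frac{\log\ell}{\ell-1}+O(A\log A)$ if $\ell\le A^{2/3}$ and $\ell\ne p$,
\item $v_\ell(\Delta)\ge n(n-4A)/\ell-kn-\ell/4$ if $A^{2/3}<\ell\le A$.
\end{enumerate}
\end{proposition}

{\bf Proof}. For the first two parts we write
$$\Delta=\prod_{i<n}i!^2\cdot\det\big(\cL(\phi_{ij})\big),\qquad\phi_{ij}=\binom ti\binom tj,$$
and use $v_\ell(i!)\log\ell=i\log\ell/(\ell-1)+O(\log A)$. In Proposition \ref{expressions} we have
$|a_s|_p\le F^{-4A-s}$, and Lemma \ref{products} gives $|\pair f{t^s\phi_{ij}}|_p\le(s+2n)^k$.
So $|\cL(\phi_{ij})|_p\le A^{O(1)}F^{-4A}$, which proves part 1.

For part 2, note that $(2A)!^2/D$ is a product of two rational functions with integer residues, one for $S_1$ and one for $S_2$. The difference of two elements
of $S$ has numerator at most $2AF$. Hence $|(2A)!^2/D'(\alpha)|_\ell\le2AF$. Furthermore
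$$\cL(\phi)=\sum_{\alpha\in S}\frac1{D'(\alpha)}\left(\pair f{\frac{\phi(t)-\phi(\alpha)}{t-\alpha}}-f(\alpha)\phi(\alpha)\right).$$
For $\phi=\phi_{ij}$ the bracket has $\ell$-adic absolute value at most $A^{O(1)}$, by Lemmas \ref{divided} and \ref{products} and by (\ref{step1}).
So $|\cL(\phi_{ij})|_\ell\le A^{O(1)}|(2A)!|_\ell^{-2}$, and part 2 follows.

Now let $\ell>A^{2/3}$ and write $v=v_\ell$. For $0\le c<\ell$ let $\pi_c$ be the number of $\alpha\in S$ with $\alpha\equiv c\pmod\ell$.
Since $A$ is large, $x$ and $f(x)$ are $\ell$-integral and $\ell^2>2AF$. Therefore, for distinct $\alpha,\alpha'$ in the class $c$,
\begin{equation}\label{simple}
v(f(\alpha))\ge-k,\qquad v(\alpha-\alpha')=1,\qquad v(D'(\alpha))=\pi_c-1.
\end{equation}
We build monic polynomials $e_0=1,e_1,e_2,\ldots$ greedily, in the manner of Bhargava's $p$-orderings \cite{Bha97}.
Let $m_{i,c}$ be the multiplicity of $c$ as a zero of $e_i$, and let $w_i=\min_c(2m_{i,c}-\pi_c)$. Put
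$e_{i+1}=(t-c)e_i$ for a $c$ which attains the minimum. We claim that
\begin{equation}\label{claim}
v(\cL(e_ie_j))\ge w-k+1,\qquad w=(w_i+w_j)/2,\qquad i,j<n.
\end{equation}

For a rational function $g$ let $v^{(c)}(g)$ be the Gauss valuation of $g(c+\ell s)\in\Q_\ell(s)$. For $g=e_ie_j/D$ we have
$v^{(c)}(g)=m_{i,c}+m_{j,c}-\pi_c\ge w$ for all $c$. By (\ref{simple}) all residues of $g$ have valuation at least $w+1$. So the sum over $S$
in $\cL(e_ie_j)$ satisfies (\ref{claim}). It also follows that the polynomial part $q$ of $g$ has $v^{(c)}(q)\ge w$ for all $c$.
As $q\in\Z_\ell[t]$, the coefficient $q_{c,b}$ of $s^b$ in $q(c+\ell s)$ has valuation at least $\max(w,b)$, for every $c\in\Z$.
By (\ref{pairing}) and (\ref{bern2}), $\pair fq$ is a $\Z_\ell$-combination of terms $\ell^{1-k}q_{c,b}B_{b'}$ with $b'\le b$.
If $B_{b'}$ is not $\ell$-integral, then $b\ge\ell-1\ge w+1$, because $w\le2n/\ell=O(A^{1/3})$. This proves (\ref{claim}).

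Write $m_c=m_{n,c}$, so that $\sum m_c=n$. From (\ref{claim}) we get
$$v(\Delta)\ge\sum_{i<n}w_i-(k-1)n=\sum_c\left(m_c-\frac{\pi_c}2\right)^2-\frac14\sum_c\pi_c^2-kn.$$
The first sum on the right is at least $(n-2A)^2/\ell$. The $\pi_c$ have mean $4A/\ell$ and lie in an interval of length $2$, so
$\sum\pi_c^2\le16A^2/\ell+\ell$. Part 3 follows.
\qed

For the remaining primes we put
$$c_F=\frac p{p-1}\sum_{0<b<F,\ p\nmid b}\frac1b,\qquad
\eta=\begin{cases}2c_F-2&\mbox{if $k+h$ is even,}\\ 4c_F-3&\mbox{if $k+h$ is odd,}\end{cases}$$
$$\theta_1(\nu)=\frac{(2\nu-3-k_0)_+^2}{2(k_0-1)},\qquad\theta_2(\nu)=0.$$

\begin{proposition}\label{large}
We have $\sum_{\ell>A}\log|\Delta|_\ell\le\big(k(2c_F-3)+\eta+\theta_h(\nu)+o(1)\big)A^2$.
\end{proposition}

{\bf Proof}. Let $\ell>A$, so that (\ref{simple}) holds. We apply Lemma \ref{minors} to the decomposition
$(\cL(t^{i+j}))=H^*-\sum_cH_c$, where
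$$H^*=\left(\pair f{t^{i+j}/D}\right)_{i,j},\qquad H_c=\Big(\sum_{\alpha\equiv c}\frac{f(\alpha)}{D'(\alpha)}\alpha^{i+j}\Big)_{i,j}.$$
All the bounds below vanish when $\ell/A$ exceeds a constant. So an error $O(1)$ for each prime contributes only $O(A)$ in total.

\emph{The matrix $H^*$.} If $h=2$ it is $\ell$-integral, because $(2^j-1)B_j\in\Z_\ell$. Let $h=1$. The number
$\binom{j+i-2}{i-2}B_j$ can fail to be $\ell$-integral only if $j=u(\ell-1)$ with $u\ge i-1$. Indeed, for $1\le u\le i-2$ the binomial coefficient
is divisible by $\ell$. So the coefficient of $t^{-s-1}$ in $f$ is $\ell$-integral for $s<(k_0-1)\ell-1$.
The polynomial part of $t^{i+j}/D$ lies in $\Z_\ell[t]$ and has degree at most $i+j-4A$. Hence at most $(2n-4A-(k_0-1)\ell)_+$ rows of $H^*$ are not
integral, and all entries have valuation $\ge-1$. Summed over $\ell>A$ with weight $\log\ell$, this gives $(\theta_1(\nu)+o(1))A^2$.

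\emph{Good and bad points.} Choose $0<b<F$ with $b\ell\equiv-a\pmod F$ and put $\beta=b/F$. Then $c_0=(a+b\ell)/F=\beta\ell+x$ is an integer in $[1,\ell]$ which is
congruent to $x$. Give $x+j$ the label $c_0+j$, and give $1-x+j$ the label $\ell+1-c_0+j$. Every point of $S$ is congruent to its label.
Call a point \emph{good} if its label lies in $[1,\ell]$, and \emph{bad} otherwise. By (\ref{step1}), $f(\alpha)\in\Z_\ell$ for good $\alpha$.
Let $b_c$ be the number of bad points in the class $c$. Then
$$\sum_cb_c=2(A-\beta\ell)_++2(A-(1-\beta)\ell)_++O(1).$$
As $\ell$ varies, $b$ is equidistributed over the units modulo $F$. The mean of $1/\beta$ is $c_F$ and the mean of $\beta$ is $1/2$. Since
$\int_1^\infty(1-\beta z)_+dz=(1-\beta)^2/(2\beta)$, we obtain
\begin{equation}\label{bad}
\sum_{\ell>A}\log\ell\sum_cb_c=(2c_F-3+o(1))A^2.
\end{equation}

\emph{The matrices $H_c$.} Let the class $c$ contain $\pi_c'$ points of $S_1$ and $\pi_c''$ points of $S_2$. These numbers are at most $2$ and differ by at most $1$.
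By the Cauchy--Binet formula, an $s\times s$ minor of $H_c$ is a sum over sets $T$ of $s$ points in the class. Each term is
$\prod_{\alpha\in T}f(\alpha)/D'(\alpha)$ times a $\Z_\ell$-multiple of the squared Vandermonde determinant of $T$. By (\ref{simple}) its valuation is at least
\begin{equation}\label{class}
-kb_c-s(\pi_c-1)+s(s-1)\ge-kb_c-\pi_c'\pi_c''.
\end{equation}
The terms $kb_c$ are summed by (\ref{bad}). It remains to account for $\eta$.

\emph{Suppose $k+h$ is odd.} Counting congruent pairs, we find
$$\sum_c\pi_c'\pi_c''=\sum_{j\in\Z}(2A-|2\beta-j|\,\ell)_++O(1).$$
Let $\beta'\ne0$ be the fractional part of $2\beta$. Only the values $u=\beta',1-\beta',1+\beta',2-\beta'$ of $|2\beta-j|$ contribute, and
$$\sum_u\int_1^\infty(2-uz)_+dz=\sum_u\frac2u-6\le\frac2{\beta'}+\frac2{1-\beta'}-3.$$
The mean of $1/\beta'$ is $c_F$ if $p$ is odd, and $c_{F/2}\le c_F$ if $p=2$. So the contribution is at most $(4c_F-3+o(1))A^2$.

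\emph{Suppose $k+h$ is even.} Then $f(1-x)=f(x)$ and $\rho(-t)=-\varepsilon\rho(t)$. Define $Y(1),\ldots,Y(\ell)$ modulo $\ell$ by
$Y(c_0)=f(x)$ and $Y(j)-\varepsilon Y(j+1)=\rho(j)$ for $1\le j<\ell$. The sequence $Y(\ell+1-j)$ satisfies the same recurrence and agrees with $Y(j)$ at $j=(\ell+1)/2$.
So the two sequences coincide, and $Y(\ell+1-c_0)=f(1-x)$. Thus $f(\alpha)\equiv Y(j)$ for every good point $\alpha$ with label $j$, in $S_1$ as well as in $S_2$.

A class contains at most one good point from each of $S_1,S_2$. If it consists of two good points $\alpha,\alpha'$, the entries of $H_c$ have the form
$(f(\alpha)g(\alpha)-f(\alpha')g(\alpha'))/(\alpha-\alpha')$ with $g(\alpha)\equiv g(\alpha')$ in $\Z_\ell$. By the congruence just proved they are $\ell$-integral.
So $H_c$ is integral whenever $b_c=0$. If $b_c\ge1$, then $\pi_c'\pi_c''$ is at most $b_c$ plus the number of $2$'s among $\pi_c',\pi_c''$.
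(When both equal $2$ we have $b_c\ge2$.) Exactly $(2A-\ell)_+$ classes have $\pi_c'=2$, and likewise for $\pi_c''$. Hence the terms $\pi_c'\pi_c''$ that we need in (\ref{class}) add up to at most
$\sum_cb_c+2(2A-\ell)_+$. By (\ref{bad}) their contribution is at most $(2c_F-2+o(1))A^2$.
\qed

\begin{theorem}\label{mainII}
Let $F=p^r>2$, let $p\nmid a$, and put $x=a/F$ and $\lambda_F=\log F+\frac{\log p}{p-1}$. Let $h\in\{1,2\}$ and $2\le k_0\le k$ with $k_0\equiv k\pmod2$.
Suppose that for some $\nu\ge4$,
$$G_h(\nu)+\theta_h(\nu)+\gamma\nu(\nu-4)+k(\nu+2c_F-3)+\eta+\tfrac18<4\nu\lambda_F.\eqno{\rm(II)}$$
If $h=1$, then $1,Z_{k_0}(x),Z_{k_0+2}(x),\ldots,Z_k(x)$ are linearly independent over $\Q$. If $h=2$, the same is true of
$1,W_{k_0}(x),W_{k_0+2}(x),\ldots,W_k(x)$.
\end{theorem}

{\bf Proof}. A linear relation provides a series $f$ as in Section \ref{padeII}, and hence the non-zero rational numbers $\Delta$.
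By Proposition \ref{small} and (\ref{mertens}),
$$\sum_{\ell\le A}\log|\Delta|_\ell\le-n(n-4A)(\log A-\gamma)-4An\lambda_F+knA+\tfrac18A^2+o(A^2),$$
where the prime $p$ is included in the sum. Add the bounds of Propositions \ref{arch} and \ref{large}. The terms with $\log A$ cancel, and (II) shows that
$\log|\Delta|+\sum_\ell\log|\Delta|_\ell<0$ for large $A$. This contradicts the product formula.
\qed

\begin{corollary}\label{primepowers}
Let $p$ be any prime, let $F>2$ be a power of $p$, and let $x=a/F$ with $p\nmid a$.
\begin{enumerate}
\item Each of $Z_4(x)$, $Z_5(x)$ and $W_3(x)$ is irrational.
\item The numbers $1,W_2(x),W_4(x)$ are linearly independent over $\Q$.
\item If $F>3$, so are $1,Z_3(x),Z_5(x)$.
\item If $F\ge37$, so are $1,Z_3(x),Z_5(x),Z_7(x)$.
\end{enumerate}
\end{corollary}

{\bf Proof}. The harmonic numbers $\mathcal H_j$ satisfy $\frac1{2j}-\frac1{12j^2}<\mathcal H_j-\log j-\gamma<\frac1{2j}$. Hence
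\begin{equation}\label{cF}
c_F=\frac{p\mathcal H_F-\mathcal H_{F/p}}{p-1}<\lambda_F+\gamma+\frac1{12(F-1)}.
\end{equation}
For the first three parts take $\nu=6$. We have
\begin{eqnarray*}
G_1(6)&=&18\log3-20\log2-18=-12.0879\ldots,\\
G_2(6)&=&9\log3+4\log2-18+\tfrac{16}3(\log2)^{3/2}=-2.2621\ldots,
\end{eqnarray*}
and $12\gamma+\frac18=7.0515\ldots$. This gives the following upper bounds for the left-hand side of (II).
$$\begin{array}{c|ccc|c|c}
\mbox{values}&h&k_0&k&\theta_h(6)&\mbox{upper bound}\\ \hline
Z_4&1&4&4&25/6&8.14+12c_F\\
Z_5&1&5&5&2&9.97+12c_F\\
W_3&2&3&3&0&10.79+10c_F\\
W_2,W_4&2&2&4&0&14.79+10c_F\\
Z_3,Z_5&1&3&5&9&16.97+12c_F
\end{array}$$
For $F=3$ we have $c_F=9/4$. The first four bounds are then at most $37.29$, while $24\lambda_3=36\log3>39.5$.

For $F>3$ it suffices to check the last bound, which is the largest. With $c_4=8/3$ it equals $48.97$, while $24\lambda_4=72\log2>49.9$.
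With $c_5=125/48$ it equals $48.22$, while $24\lambda_5=30\log5>48.28$. For $F\ge7$ it is less than $24.07+12\lambda_F$ by (\ref{cF}),
and $12\lambda_F>12\log8>24.9$.

For part 4 take $h=1$, $k_0=3$, $k=7$ and $\nu=7$. Then $G_1(7)=-19.0839\ldots$ and $\theta_1(7)=16$. The left-hand side of (II) is less than
$35.17+16c_F<44.45+16\lambda_F$. For prime powers $F\ge37$ we have $12\lambda_F>44.5$, so (II) holds.
\qed

For large $k$ the choice $\nu=k$ shows that (II) holds as soon as $\log F\ge(\frac12+o(1))k\log k$. The criterion of \cite{KP26} requires
$\log F\ge(1+o(1))k\log k$.

\begin{corollary}\label{Lvalues}
Let $\chi_8$ be the even character of conductor $8$. Each of the triples
$$1,\ \zeta_3(2),\ \zeta_3(4)\qquad\mbox{and}\qquad1,\ L_2(2,\chi_8),\ L_2(4,\chi_8)$$
is linearly independent over $\Q$. Moreover $L_2(3,\chi_8)$ is irrational.
\end{corollary}

{\bf Proof}. Apply parts 1 and 2 of Corollary \ref{primepowers} at $x=2/3$ and $x=1/4$, and use the formulas of the Appendix.
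\qed

Kawashima and Po\"els \cite{KP26} ask whether $1,\zeta_p(3),\zeta_p(5)$ are independent for $p=2,3$. For $p=2$ this is the case $F=4$ of part 3 of
Corollary \ref{primepowers}. For $p=3$ it is the excluded case $F=3$, which our estimates do not reach.

\section{Appendix: $p$-adic $L$-values}
We use the normalisations of \cite{Beu08}. With $\omega$ the Teichm\"uller character, the $p$-adic Hurwitz zeta function satisfies
$$H_p(k,a,F)=F^{-k}\omega(a)^{k-1}Z_k(a/F).$$
If $\chi$ has period $F$, and $F$ is divisible by $p$ (by $4$ when $p=2$), then
$$L_p(k,\chi)=\sum_{0<a<F,\ p\nmid a}\chi(a)H_p(k,a,F).$$
The trivial character gives $\zeta_p(k)$. For even $\chi$ the terms for $a$ and $F-a$ are equal, by Proposition \ref{functional}. Hence
$$\zeta_2(k)=2\cdot4^{-k}Z_k(1/4),\qquad\zeta_3(k)=2\cdot3^{-k}Z_k(1/3),$$
$$L_2(k,\chi_8)=2\cdot8^{-k}\big(Z_k(1/8)-Z_k(5/8)\big)=2\cdot4^{-k}W_k(1/4).$$
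Finally $W_k(2/3)=(2^{1-k}+(-1)^k)Z_k(1/3)$, which is a non-zero rational multiple of $\zeta_3(k)$.

\end{document}
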